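\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conv}[thm]{Convention}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Differentiability of the asymptotic entropy]{Differentiability of the asymptotic entropy without moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group or a Zariski dense discrete subgroup of a semisimple Lie group. We prove that the asymptotic entropy of non-elementary random walks on $G$ is locally Lipschitz and continuously differentiable in the step distribution. The only integrability assumption on the walk is finite entropy. This solves a problem raised by Choi. Along bounded perturbations the derivative is H\"older of every exponent less than $1$, and we show that it need not be Lipschitz, even on a free group. The main step is the estimate $H(\mu^{*n})=nh(\mu)+O(\log n)$, which holds however heavy the tail of $\mu$ is.

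\noindent{\bf MSC classes:} 20F67, 22E40, 60B15, 60G50
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a countable group $G$. Its \emph{entropy} and its \emph{asymptotic entropy} are
\[
H(\mu):=-\sum_{g\in G}\mu(g)\log\mu(g),\qquad h(\mu):=\lim_{n\to\infty}\frac{H(\mu^{*n})}{n}.
\]
When $H(\mu)$ is finite, $h(\mu)$ vanishes exactly when the Poisson boundary is trivial (\cite{Der}, \cite{KV}). No metric enters these definitions, so one would like to understand how $h(\mu)$ varies with $\mu$ assuming nothing but $H(\mu)<\infty$. We do this in two settings.

Let $\Gamma_\mu$ be the semigroup generated by $\supp\mu$. We call $\mu$ \emph{non-elementary} if one of the following holds.
\begin{itemize}
\item[(H)] $G$ acts by isometries on a geodesic Gromov hyperbolic space, and $\Gamma_\mu$ contains two independent loxodromic elements, one of which is WPD.
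\item[(L)] $G$ is a discrete subgroup of a non-compact group $\mathbf G$, the real points of a connected semisimple algebraic group, and $\Gamma_\mu$ is Zariski dense in $\mathbf G$.
\end{itemize}
Case (H) covers acylindrically hyperbolic groups \cite{Osin}, such as non-elementary hyperbolic groups, mapping class groups and $\operatorname{Out}(F_N)$. It also covers WPD contracting isometries of geodesic metric spaces, since these become WPD loxodromics on a quasi-tree \cite[Theorem H]{BBF}. Case (L) covers $\mathrm{SL}_d(\mathbb Z)$ and its Zariski dense subgroups.

We say that $\mu_k\to\mu$ \emph{in entropy} if $\mu_k\to\mu$ pointwise and $H(\mu_k)\to H(\mu)<\infty$. Our starting point is the following result of Choi, who reports that Erschler and Frisch found it independently. It extends \cite{EK} and \cite{GMM}.

\begin{thm}[\cite{Choi}]\label{thm:choi}
If $\mu$ satisfies {\rm (H)} and $\mu_k\to\mu$ in entropy, then $h(\mu_k)\to h(\mu)$.
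\end{thm}

In the same paper, Choi proves that the escape rate is Lipschitz and differentiable under its own natural hypothesis, a finite first moment. He singles out as a very challenging problem the differentiability of $h$ under finite entropy alone.

To state our solution, we replace the length of $g$ by its information content. For a signed measure $\eta$ and a function $\mu:G\to[0,1]$, let
\[
\|\eta\|_0:=\sum_{g\in G}|\eta(g)|,\qquad \|\eta\|_\mu:=\sum_{g\in G}|\eta(g)|\,\big(1-\log\mu(g)\big),
\]
where $0\cdot\infty=0$.

\begin{theorem}\label{thm:Lip}
Let $\mu$ be a non-elementary probability measure and let $B>0$. There exist $C,\epsilon>0$ such that
\[
|h(\mu_1)-h(\mu_0)|\le C\,\|\mu_1-\mu_0\|_{\max(\mu_0,\mu_1)}
\]
for all probability measures $\mu_0,\mu_1$ with $\|\mu_i-\mu\|_0<\epsilon$ and $H(\mu_i)\le B$.
\end{theorem}

\begin{theorem}\label{thm:diff}
Let $\mu$ be a non-elementary probability measure with $H(\mu)<\infty$, let $\eta$ be a signed measure with $\|\eta\|_\mu<\infty$, and let $\{\mu_t\}_{t\in[-1,1]}$ be probability measures such that $\mu_0=\mu$ and
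\[
\|\mu_t-\mu-t\eta\|_\mu=o(t).
\]
Then $t\mapsto h(\mu_t)$ is differentiable at $0$, and its derivative is
\[
\sigma(\mu,\eta):=-\lim_{n\to\infty}\frac1n\sum_{i=1}^n\sum_{z\in G}\big(\mu^{*(i-1)}*\eta*\mu^{*(n-i)}\big)(z)\,\log\mu^{*n}(z).
\]
The derivative is continuous in the following sense. If non-elementary measures $\mu_k$ converge to $\mu$ in entropy, and signed measures $\eta_k$ of total mass zero converge pointwise to $\eta$ with $\|\eta_k\|_{\mu_k}\to\|\eta\|_\mu$, then $\sigma(\mu_k,\eta_k)\to\sigma(\mu,\eta)$.
\end{theorem}

The measures need not be symmetric, and their supports need not generate $G$. The logarithmic weight cannot be omitted: for measures carried by a free basis of a subgroup of infinite rank we have $h=H$, whose derivative is $-\sum\eta\log\mu$. Theorem \ref{thm:Lip} allows the support to change, and it gives a modulus of continuity for Theorem \ref{thm:choi}.

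For finitely supported measures on hyperbolic groups, Ledrappier \cite{Led} proved that $h$ is Lipschitz, Mathieu \cite{Mat} differentiated it in the symmetric case, and Gou\"ezel \cite{Gou17} proved that it is analytic. Mathieu and Sisto \cite{MS} obtained Lipschitz continuity and differentiability on acylindrically hyperbolic groups, under assumptions that include an exponential tail. These proofs go through the Martin boundary or the Green metric. An obstacle to extending them is that the Martin boundary of a hyperbolic group can be pathological already for measures with an exponential moment \cite{Gou15}. In case (L), Silva \cite{Sil} proved continuity of $h$ for subgroups of $\mathrm{SL}_d(\R)$ under a logarithmic moment condition.

We next determine how much more regularity finite entropy provides.

\begin{theorem}\label{thm:second}
\begin{enumerate}
\item Let $\mu$ be a non-elementary probability measure with $H(\mu)<\infty$. Let $\eta$ have total mass zero and satisfy $|\eta|\le\mu$, and put $F(t):=h(\mu+t\eta)$. Then there exists $C$ such that
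\[
|F'(t)-F'(s)|\le C\,|t-s|\log^2\frac{2}{|t-s|}\qquad(-\tfrac12\le s<t\le\tfrac12).
\]
In particular, $F$ is $C^{1,\alpha}$ on this interval for every $\alpha<1$.
\item On the free group of rank two, there are such $\mu$ and $\eta$, where $\mu$ has finite first moment and $\eta$ is supported on two points, for which
\[
\lim_{t\to0}\frac{F(t)+F(-t)-2F(0)}{t^2}=-\infty .
\]
\end{enumerate}
\end{theorem}

Thus $h$ can fail to be twice differentiable. In contrast, the escape rate on a free group has derivatives of higher order under a first moment condition \cite{Choi}. The measure in (2) is carried by a free subsemigroup.

The positive results rest on an estimate for the information lost under multiplication. In averaged form it reads as follows.

\begin{theorem}\label{thm:log}
Let $\mu$ be a non-elementary probability measure with $H(\mu)<\infty$. There exists $C$ such that, for all $n\ge2$ and all probability measures $\lambda$ on $G$ with finite entropy,
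\[
H(\mu^{*n}*\lambda)\ge H(\mu^{*n})+H(\lambda)-C\log n,
\qquad
0\le H(\mu^{*n})-nh(\mu)\le C\log n .
\]
\end{theorem}

The order $\log n$ is optimal. The simple random walk on a free group is uniform on each sphere, and this gives $H(\mu^{*n})=nh(\mu)+\frac12\log n+O(1)$.

The closest earlier argument is the pin-down method of Chawla, Forghani, Frisch and Tiozzo (\cite{CFFT1}, \cite{CFFT2}), which identifies the Poisson boundary in both of our settings and is used in \cite{Choi}. They recover the position at time $n$ from the limit point and additional data of entropy $o(n)$, essentially the distance travelled. We follow them in locating the walk along a geodesic or a flat. However, a rate is needed here, and for heavy tails the distance travelled is too expensive to record.

Instead, we follow the geodesic and count the typical positions whose own geodesics have not yet branched off from it. There are $e^{O(n)}$ of them at the start, and their number is halved at most of the places where the walk made a Schottky step. Hence there are only $O(n)$ such places, however long the geodesic is. This counting is the principle behind the heavy path decomposition of trees \cite{ST}. Our use of Schottky sets comes from \cite{AMS}, \cite{BMSS} and \cite{Gou22}, although we do not need pivotal times. The idea of deducing regularity from a defect of additivity comes from \cite{MS} and \cite{Choi}.

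Section \ref{sec:prelim} collects standard facts. Section \ref{sec:decode} reduces the geometry to a single combinatorial statement (Proposition \ref{prop:decode}). Section \ref{sec:defect} turns it into a probabilistic estimate (Proposition \ref{prop:defect}) and proves Theorem \ref{thm:log}. Theorems \ref{thm:Lip} and \ref{thm:diff} are proved in Section \ref{sec:diff}, and Theorem \ref{thm:second} in Section \ref{sec:second}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random walks}

Given $\mu$, let $g_1,g_2,\dots$ be independent with law $\mu$, and write
\[
Z_n:=g_1\cdots g_n,\quad Y_n:=-\log\mu^{*n}(Z_n),\quad H_n:=H(\mu^{*n})=\E Y_n,\quad w(g):=1-\log\mu(g).
\]
We have $0\le Y_n\le-\sum_{i\le n}\log\mu(g_i)$. The sequence $H_n$ is nondecreasing and subadditive. We will use Gibbs' inequality $H(\lambda)\le-\sum\lambda\log\lambda'$ for probability measures $\lambda,\lambda'$, and the following form of dominated convergence.

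\begin{fact}\label{fact:DCT}
Let $\phi_k\to\phi$ and $\Phi_k\to\Phi$ pointwise on a countable set. If $|\phi_k|\le\Phi_k$ and $\sum\Phi_k\to\sum\Phi<\infty$, then $\sum\phi_k\to\sum\phi$.
\end{fact}

\subsection{Hyperbolic spaces}

Let $X$ be a geodesic space with basepoint $o$, whose Gromov products satisfy $(x,z)_p\ge\min\{(x,y)_p,(y,z)_p\}-\delta$. Two loxodromic isometries are \emph{independent} if they have no common fixed point at infinity. A loxodromic $g\in G$ is \emph{WPD} if, for every $K$, the set
\[
\{x\in G: d(o,xo)\le K,\ d(g^No,xg^No)\le K\}
\]
is finite for all large $N$. (Requiring this for some $N=N(K)$ is equivalent, because an isometry that almost fixes $o$ and $g^No$ almost fixes the orbit points between them.) We recall the local-to-global principle for chains, cf.\ \cite[Section 3]{Gou22}.

\begin{lem}\label{lem:chain}
Suppose that $(x_{i-1},x_{i+1})_{x_i}\le K$ for $0<i<k$, and $d(x_i,x_{i+1})>2K+3\delta$ for $0<i<k-1$. Then $(x_i,x_l)_{x_j}\le K+2\delta$ whenever $0\le i<j<l\le k$.
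\end{lem}

\begin{proof}
We have $(x_i,x_{j+1})_{x_j}\le K+\delta$ by induction on $j>i$. Indeed, the previous case gives $(x_i,x_{j-1})_{x_j}=d(x_{j-1},x_j)-(x_i,x_j)_{x_{j-1}}>K+2\delta$, and we apply hyperbolicity at $x_j$. Symmetrically, $(x_{j+1},x_l)_{x_j}>K+2\delta$ for $l>j+1$. One more application of hyperbolicity at $x_j$ concludes.
\end{proof}

\subsection{Semisimple groups}\label{subsec:Lie}

For the facts below, see \cite[Chapter 6]{BQ}. Let $\mathbf G=\mathbf K\mathbf A^+\mathbf K$ be a Cartan decomposition. For each $x\in\mathbf G$ we fix an expression $x=k_xa_xl_x$, and for each simple restricted root $\alpha$ we put $\tau_\alpha(x):=\alpha(\log a_x)$.

For each $\alpha$ there is an irreducible real representation $V_\alpha$ whose highest weight is a positive multiple of the fundamental weight of $\alpha$, and whose highest weight space is a line $\R e_\alpha$. It carries a $\mathbf K$-invariant inner product for which the weight spaces are orthogonal and $|e_\alpha|=1$. The two largest singular values of $x$ on $V_\alpha$ are $\|x\|_\alpha=|a_xe_\alpha|$ and $e^{-\tau_\alpha(x)}\|x\|_\alpha$. Both $(\tau_\alpha(x))_\alpha$ and $(\log\|x\|_\alpha)_\alpha$ are systems of linear coordinates for $\log a_x$. Every Zariski dense subsemigroup contains an element that is \emph{proximal} in all the $V_\alpha$, meaning that it has a unique eigenvalue of maximal modulus, counted with multiplicity.

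Let $\mathbf P$ be the minimal parabolic subgroup preserving the lines $\R e_\alpha$, and let $\mathbf N^-$ be the opposite unipotent subgroup. The open Bruhat cell $\mathbf N^-\mathbf P\cong\mathbf N^-\times\mathbf P$ is the set where no $\langle xe_\alpha,e_\alpha\rangle$ vanishes. We use these facts in the following form.

\begin{fact}\label{fact:Bruhat}
\begin{enumerate}
\item If $x$ is bounded and all $|\langle xe_\alpha,e_\alpha\rangle|$ are bounded below, then $x=n^-b^+$ with bounded $n^-\in\mathbf N^-$ and $b^+\in\mathbf P$.
\item If $n^-\in\mathbf N^-$ and $b^+\in\mathbf P$ are bounded, then $an^-a^{-1}$ and $a^{-1}b^+a$ are bounded, uniformly in $a\in\mathbf A^+$.
\end{enumerate}
\end{fact}

\section{Decoding sets}\label{sec:decode}

We look for a finite set $S$ such that, for most $s\in S$, a product $usv$ nearly determines $u$ among a given set $A$ of candidates. The exceptional choices of $s$ must be of two kinds, one depending only on $(A,u)$ and the other only on $v$.

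\begin{definition}\label{dfn:decode}
A nonempty finite set $S\subseteq G$ is a \emph{decoding set} if there are constants $C_0,r$ and subsets
\[
L_A(u)\subseteq S\quad(A\subseteq G\text{ finite},\ u\in A),\qquad R(v)\subseteq S\quad(v\in G),
\]
each with at most $\#S/16$ elements, such that for every nonempty finite $A\subseteq G$ and every $z\in G$,
\[
\#\big\{u\in A: z=usv\text{ for some }v\in G,\ s\in S\setminus(L_A(u)\cup R(v))\big\}\le C_0(1+\log\#A)^r .
\]
\end{definition}

The bound involves the cardinality of $A$ and not its diameter. This is why no moment condition will appear.

\begin{prop}\label{prop:decode}
If $\mu$ is non-elementary, then $\supp\mu^{*m}$ contains a decoding set for some $m$.
\end{prop}

\subsection{Halving lemma}

Let $\Omega$ be a set with a symmetric function $(\cdot|\cdot):\Omega^2\to[0,\infty]$ such that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta$.

\begin{lem}\label{lem:halve}
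Let $A,S$ be nonempty finite sets and let $K,D\ge1$. For each $u\in A$, let $\tau(u)\in\R$, $S(u)\subseteq S$ and points $x_{u,s}\in\Omega$, $s\in S(u)$, be given. Suppose that for each $s\in S(u)$,
\begin{enumerate}
\item $(x_{u,s}|x_{u,s'})\ge\tau(u)-K$ for all $s'\in S(u)$;
\item $(x_{u,s}|x_{u,s'})\ge\tau(u)+K$ for at most $D$ elements $s'\in S(u)$.
\end{enumerate}
Then one can declare at most $2D$ elements of each $S(u)$ \emph{heavy for $u$} so that, for every $\zeta\in\Omega$, the set
\[
\big\{\tau(u): u\in A,\ (\zeta|x_{u,s})\ge\tau(u)+K+2\delta\text{ for some }s\in S(u)\text{ not heavy for }u\big\}
\]
is covered by at most $C(1+\log\#A)$ unit intervals. Here $C$ depends only on $K$, $\delta$ and $\#S$.
\end{lem}

\begin{proof}
Let $P$ be the family of all points $x_{u,s}$, counted with multiplicity. Put
\[
O(u,s):=\{y\in P:(x_{u,s}|y)\ge\tau(u)+K+\delta\},\qquad O(u):=\bigcup_{s\in S(u)}O(u,s).
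\]
Call $s$ heavy for $u$ if $\#O(u,s)>\frac12\#O(u)$. By (2), for fixed $u$ each $y$ lies in at most $D$ of the sets $O(u,s)$. Hence at most $2D$ elements are heavy for $u$.

Fix $\zeta$, and let $N(T):=\#\{y\in P:(\zeta|y)\ge T\}$. Let $(u,s)$ be as in the conclusion and write $K':=K+2\delta$. The points counted by $N(\tau(u)+K')$ include $x_{u,s}$, and they all lie in $O(u,s)$. If $y\in O(u,s')$, then (1) and the chain $\zeta,x_{u,s},x_{u,s'},y$ give $(\zeta|y)\ge\tau(u)-K'$. Therefore
\[
N(\tau(u)-K')\ge\#O(u)\ge2\,\#O(u,s)\ge2N(\tau(u)+K')\ge2 .
\]
The function $N$ is nonincreasing and at most $\#A\,\#S$. So every $2K'$-separated set of such values $\tau(u)$ has at most $\log_2(\#A\,\#S)$ elements. Taking a maximal one proves the lemma.
\end{proof}

\subsection{WPD actions}

\begin{proof}[Proof of Proposition \ref{prop:decode} in case {\rm (H)}]
Let $g,f\in\Gamma_\mu$ be independent loxodromics, with $g$ WPD. For large $k$ the element $g^kf^k$ is loxodromic. Its fixed points converge to $g^+$ and $f^-$ without being equal to them. Hence we can choose $f_1,\dots,f_{48}\in\Gamma_\mu$ such that $g,f_1,\dots,f_{48}$ are pairwise independent. After passing to powers, they all lie in the support of one convolution power of $\mu$. Let $K_0$ bound the Gromov products at $o$ between orbit points of any two distinct cyclic groups among $\langle g\rangle,\langle f_1\rangle,\dots,\langle f_{48}\rangle$. For a large integer $N$, put
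\[
s_i:=f_i^Ng^Nf_i^N,\qquad S:=\{s_1,\dots,s_{48}\},
\]
\[
S(u):=\{s_i:(u^{-1}o,f_i^No)_o\le K_0+\delta\},\qquad R(v):=\{s_i:(f_i^{-N}o,vo)_o>K_0+\delta\}.
\]
By hyperbolicity, $S\setminus S(u)$ and $R(v)$ have at most one element each. Below, $O(1)$ is uniform in $N,u,v$.

For $i\neq j$, apply Lemma \ref{lem:chain} to the chain $s_io,\ f_i^Ng^No,\ f_i^No,\ o,\ f_j^No,\ f_j^Ng^No,\ s_jo$. It gives $(s_io,s_jo)_o=O(1)$, and $d(o,s_io)\to\infty$ as $N\to\infty$. In particular the $s_i$ are distinct. If $s_i\in S(u)\setminus R(v)$, the lemma also applies to
\begin{equation}\label{eqn:six}
o,\quad uo,\quad uf_i^No,\quad uf_i^Ng^No,\quad us_io,\quad us_ivo,
\end{equation}
and it applies to the first five points as soon as $s_i\in S(u)$. With $\tau(u):=d(o,uo)$, we obtain
\begin{align*}
(uso,us'o)_o&=\tau(u)+(so,s'o)_o+O(1)&&(s,s'\in S(u)),\\
(uso,usvo)_o&=\tau(u)+d(o,so)+O(1)&&(s\in S(u)\setminus R(v)).
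\end{align*}
By the first line, Lemma \ref{lem:halve} applies to any nonempty finite $A\subseteq G$, with $x_{u,s}=uso$, $D=1$ and $K=O(1)$. Let $L_A(u)$ consist of $S\setminus S(u)$ and the elements heavy for $u$. It has at most $3=\#S/16$ elements.

Fix $z$, and consider the factorizations $z=usv$ counted in Definition \ref{dfn:decode}. For large $N$, the second line shows that Lemma \ref{lem:halve} with $\zeta=zo$ confines $\tau(u)$ to $C(1+\log\#A)$ unit intervals.

Now take two such factorizations $z=us_iv=u's_iv'$, with the same $i$ and with $|\tau(u)-\tau(u')|\le1$. By Lemma \ref{lem:chain} for \eqref{eqn:six}, the points $uf_i^No$ and $u'f_i^No$ are $O(1)$-close to $[o,zo]$, and their distances from $o$ differ by $O(1)$. They are therefore $O(1)$-close to each other. The same holds for $uf_i^Ng^No$ and $u'f_i^Ng^No$. Thus $f_i^{-N}u^{-1}u'f_i^N$ moves both $o$ and $g^No$ by $O(1)$. As this bound does not depend on $N$, the WPD property lets us fix $N$ so that $u^{-1}u'$ lies in a finite set independent of $A$ and $z$. Hence $S$ is a decoding set with $r=1$.
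\end{proof}

\subsection{Discrete subgroups of semisimple groups}

\begin{proof}[Proof of Proposition \ref{prop:decode} in case {\rm (L)}]
Let $d_\alpha:=\dim V_\alpha$ and $M:=48\sum_\alpha d_\alpha$. We work in all the $V_\alpha$ at once and usually omit the index $\alpha$.

\emph{Step 1: choice of $S$.} Let $\gamma\in\Gamma_\mu$ be proximal in every $V_\alpha$, so that $\gamma^k/\|\gamma^k\|$ converges up to sign to a rank one map $p\otimes\phi$. By irreducibility and Zariski density, there are $x_i,y_i\in\Gamma_\mu$ ($i\le M$) such that, for every $\alpha$, any $d_\alpha$ of the vectors $x_ip$ are linearly independent, any $d_\alpha$ of the forms $\phi\circ y_i$ are linearly independent, and $\phi(y_ix_ip)\ne0$.

For large $k$, each $f_i:=x_i\gamma^ky_i$ is then proximal, with attracting line near $\R x_ip$ and repelling hyperplane near $\ker(\phi\circ y_i)$. After passing to powers, the $f_i$ lie in the support of one convolution power of $\mu$. Put $s_i:=f_i^N$ and $S:=\{s_1,\dots,s_M\}$. As $N\to\infty$,
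\begin{equation}\label{eqn:rankone}
s_i/\|s_i\|=\pm\,p_i\otimes\phi_i+o(1),
\end{equation}
where any $d_\alpha$ of the unit vectors $p_i$ are independent, and so are any $d_\alpha$ of the unit forms $\phi_i$. By compactness there is $c\in(0,1)$ with the following property. Each unit form has modulus less than $c$ on fewer than $d_\alpha$ of the $p_i$, and on each unit vector fewer than $d_\alpha$ of the $\phi_i$ have modulus less than $c$.

For $x\in\mathbf G$ let $U_x:=k_xe$ and $\phi_x:=\langle l_x\,\cdot\,,e\rangle$, so that $|xq|\ge\|x\|\,|\phi_x(q)|$ for all $q$. Define
\[
S(u):=\{s_i:|\phi_u(p_i)|\ge c\text{ for all }\alpha\},\qquad R(v):=\{s_i:|\phi_i(U_v)|<c\text{ for some }\alpha\}.
\]
Both $S\setminus S(u)$ and $R(v)$ have at most $\sum d_\alpha$ elements. All estimates below are uniform in $u$, $v$ and large $N$.

\emph{Step 2: the Cartan projection of $u$.} On the projective space of $V_\alpha$ we use the metric $d(q,q')=|q\wedge q'|/(|q||q'|)$, with $(q|q'):=-\log d(q,q')$ and $\delta=\log2$. For unit vectors $q,q'$,
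\begin{equation}\label{eqn:proj}
e^{-\tau(u)}\,|\phi_u(q)\phi'_u(q')-\phi'_u(q)\phi_u(q')|\le d(uq,uq')\le\frac{e^{-\tau(u)}\,d(q,q')}{|\phi_u(q)\phi_u(q')|},
\end{equation}
where $\phi'_u$ is a unit form orthogonal to $\phi_u$ that corresponds to the second singular value of $u$. If $q=p_i$ with $s_i\in S(u)$, the linear form in $q'$ inside the absolute value on the left has norm at least $c$. So $d(up_i,up_j)\ge c^2e^{-\tau(u)}$ with fewer than $d_\alpha$ exceptions $j$, while $d(up_i,up_j)\le c^{-2}e^{-\tau(u)}$ for all $s_j\in S(u)$.

Hence Lemma \ref{lem:halve} applies for each $\alpha$, with $x_{u,s_i}=up_i$, $D=d_\alpha$ and $K=1-2\log c$. Let $L_A(u)$ consist of $S\setminus S(u)$ and the elements that are heavy for $u$ for some $\alpha$. It has at most $3\sum d_\alpha=M/16$ elements.

Let $s_i\in S(u)\setminus R(v)$, $y:=s_iv$ and $z:=uy$. The form $\phi_i\circ v$ has norm at least $c\|v\|$, and $|up_i|\ge c\|u\|$. By \eqref{eqn:rankone}, $y/(\|s_i\|\|v\|)$ is $o(1)$-close to a rank one map of norm at least $c$ with image $\R p_i$. For large $N$ it follows that
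\begin{equation}\label{eqn:align}
\tfrac{c^2}{2}\|u\|\|s_i\|\|v\|\le\|z\|\le\|u\|\|y\|,\qquad|\phi_u(U_y)|\ge\tfrac c2,\qquad e^{-\tau(y)}=o(1).
\end{equation}
The vector $q:=yl_z^{-1}e$ satisfies $uq=\|z\|U_z$. So $|q|\ge\frac{c^2}2\|s_i\|\|v\|$, which forces $d(q,p_i)=o(1)$. Now \eqref{eqn:proj} gives $d(U_z,up_i)=o(1)\,e^{-\tau(u)}$. We can thus use Lemma \ref{lem:halve} with $\zeta=U_z$. For the elements $u$ counted in Definition \ref{dfn:decode}, it confines $(\tau_\alpha(u))_\alpha$ to $C(1+\log\#A)^r$ unit cubes, where $r$ is the real rank of $\mathbf G$.

\emph{Step 3: each cube accounts for boundedly many $u$.} By \eqref{eqn:align}, $a_z^{-1}a_ua_y$ is bounded, and so $e^{-\tau(z)}=o(1)$. Since $\phi_u(U_y)=\langle l_uk_ye,e\rangle$, Fact \ref{fact:Bruhat} gives $l_uk_y=n^-b^+$ with bounded factors. Then $\beta:=k_ua_un^-a_u^{-1}$ is bounded, and
\[
u=\beta\,a_u\cdot(n^-)^{-1}l_u,\qquad z=\beta\,a_ua_y\cdot(a_y^{-1}b^+a_y)\,l_y .
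\]
In other words, $u=\beta a_u$ and $z=\beta a_z$ up to bounded factors on the right.

Take a second factorization of $z$, with data $u',\beta'$, and with $u'$ in the same cube as $u$. Put $x:=\beta^{-1}\beta'$. Both $x$ and $x':=a_z^{-1}xa_z$ are bounded. The norm of $xe=a_zx'e/\|z\|$ is bounded below, and its component orthogonal to $e$ is $O(e^{-\tau(z)})=o(1)$. So for large $N$ we have $x=n_1^-b_1^+$ with bounded factors.

We now use Fact \ref{fact:Bruhat}(2). As $a_z^{-1}b_1^+a_z$ and $x'$ are bounded, so is $a_z^{-1}n_1^-a_z$. Conjugating by $a_za_u^{-1}$, which equals $a_y$ up to a bounded factor, we see that $a_u^{-1}n_1^-a_u$ is bounded. Hence $a_u^{-1}xa_u$ is bounded. Since $a_u^{-1}a_{u'}$ is bounded, $u^{-1}u'$ lies in a fixed compact set. Discreteness of $G$ finishes the proof.
\end{proof}

\section{Logarithmic growth of the defect}\label{sec:defect}

No further geometry is needed for the positive results.

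\begin{conv}\label{conv:U}
We fix a decoding set $S$, an integer $m\ge1$ and constants $\epsilon_0,B_0>0$. Let $\U$ be the set of probability measures $\mu$ such that $H(\mu)\le B_0$ and $\mu^{*m}(s)\ge\epsilon_0$ for all $s\in S$. Constants $C$ depend only on these data and may change from line to line.
\end{conv}

Let $\mu$ be non-elementary, take $S$ and $m$ from Proposition \ref{prop:decode}, and let $\epsilon_0:=\frac12\min_S\mu^{*m}$. Then
\begin{equation}\label{eqn:nbhd}
\|\mu'-\mu\|_0<\epsilon_0/m\ \text{ and }\ H(\mu')\le B_0\quad\Longrightarrow\quad\mu'\in\U .
\end{equation}

Let $V$ be a random element of $G$ with law $\lambda$, independent of $g_1,\dots,g_a$. The \emph{defect} is the information needed to recover $Z_a$ from $Z_aV$:
\[
\Delta:=-\log\frac{\mu^{*a}(Z_a)\,\lambda(V)}{(\mu^{*a}*\lambda)(Z_aV)}\ \ge0 .
\]
When $H(\lambda)<\infty$, we have $\E\Delta=H_a+H(\lambda)-H(\mu^{*a}*\lambda)$. The defect need not be square integrable. The next estimate shows that, outside a rare event, its heavy part involves only $O(\log n)$ steps.

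\begin{prop}\label{prop:defect}
Let $\mu\in\U$, $n\ge2$ and $1\le a\le n$, and let $\lambda$ be arbitrary. On an extension of the probability space,
\[
\Delta\le\Xi+\sum_{i\in I}w(g_i)+1_E\sum_{i\le a}w(g_i),
\]
where $\Xi\ge0$ and $\|\Xi\|_{L^2}\le C\log n$, the set $I\subseteq\{1,\dots,a\}$ is deterministic with $\#I\le C\log n$, and the event $E$ satisfies $\Prob(E\mid g_i)\le n^{-4}$ for each $i\le a$.
\end{prop}

\begin{proof}
Suppose that $q(x|z)\ge0$ satisfies $\sum_xq(x|z)\le1$ for all $z$. Since $e^{-\Delta}$ is the conditional probability of the value of $Z_a$ given $Z_aV$, we have $\E[e^\Delta q(Z_a|Z_aV)]\le1$. By Markov's inequality,
\begin{equation}\label{eqn:guess}
\Delta\le-\log q(Z_a|Z_aV)+\Xi_0,\qquad\text{where }\Xi_0\ge0\text{ and }\Prob(\Xi_0>t)\le e^{-t}.
\end{equation}
It remains to construct a good $q$. Let $p:=\epsilon_0\#S$, and let $k=O(\log n)$ be the least integer with $2(1-p/2)^{k-1}\le n^{-4}$. If $a\le km$, take $q(x|z)=\mu^{*a}(x)$, $I=\{1,\dots,a\}$ and $E=\emptyset$. Otherwise let $I$ consist of the last $km$ indices up to $a$. Divide it into blocks $\{n_j+1,\dots,n_j+m\}$, $j=1,\dots,k$.

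\emph{Step 1: the kernel.} For $u\in\supp\mu^{*n_j}$ let $T_j(u):=\lceil-\log\mu^{*n_j}(u)\rceil$. Let $L_j(u):=L_A(u)$, where $A=\{\mu^{*n_j}\ge e^{-T_j(u)}\}$. Note that $\log\#A\le T_j(u)$. Put
\[
q_j(u|z):=\frac1{2C_0(1+T_j(u))^{r+2}}
\]
if $z=usv$ for some $v\in G$ and $s\in S\setminus(L_j(u)\cup R(v))$, and $q_j(u|z):=0$ otherwise. Grouping the elements $u$ by the value of $T_j(u)$ and using Definition \ref{dfn:decode}, we get $\sum_uq_j(u|z)\le\frac12\sum_{T\ge0}(1+T)^{-2}\le1$. We may therefore take
\[
q(x|z):=\frac12\mu^{*a}(x)+\frac1{2k}\sum_{j=1}^k\sum_uq_j(u|z)\,\mu^{*(a-n_j)}(u^{-1}x).
\]

\emph{Step 2: the exceptional event.} Write $Z_aV=u_js_jv_j$, where $u_j=Z_{n_j}$ and $s_j$ is the product of the $j$-th block. If $s_j\in S$, mark this block with probability $\epsilon_0/\mu^{*m}(s_j)$, using independent coins. Then the blocks are marked independently with probability $p$, and the product of a marked block is uniform on $S$. Let $E$ be the event that $s_j\in L_j(u_j)\cup R(v_j)$ for every marked $j$.

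Fix $i\le a$, and ignore the mark of the block containing $i$, if there is one. Condition on $V$, the marks, and all steps outside the $N$ remaining marked blocks. The products of these blocks are independent and uniform on $S$. On $E$, either at least $N/2$ of them satisfy $s_j\in L_j(u_j)$, or at least $N/2$ satisfy $s_j\in R(v_j)$.

For a given set of $l$ blocks, the first condition holds on all of them with probability at most $16^{-l}$, as we see by revealing the blocks from left to right. For the second condition we reveal them from right to left. So $E$ has conditional probability at most $2\cdot2^N16^{-N/2}=2\cdot2^{-N}$. Averaging over the marks gives $\Prob(E\mid g_i)\le2(1-p/2)^{k-1}\le n^{-4}$.

\emph{Step 3: conclusion.} Let $J:=\sum_{i\le a}w(g_i)$. The first term of $q$ always gives $-\log q(Z_a|Z_aV)\le\log2+J$. Outside $E$, some $q_j(u_j|Z_aV)$ is nonzero, and $T_j(u_j)\le J$. In that case
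\[
-\log q(Z_a|Z_aV)\le\log(4kC_0)+(r+2)\log(1+J)+\sum_{i\in I}w(g_i).
\]
Since $\E(1+J)\le Cn$, we have $\Prob(\log(1+J)>\log(Cn)+t)\le e^{-t}$. Thus $\|\log(1+J)\|_{L^2}\le C\log n$, and the proposition follows from \eqref{eqn:guess}.
\end{proof}

\begin{cor}\label{cor:defect}
In Proposition \ref{prop:defect}, we have $\E\Delta\le C\log n$. Suppose moreover that $V=g_{a+1}\cdots g_n$, and let $M_n:=\sum_{i\le n}f(g_i)$ for a bounded function $f$ of $\mu$-mean zero. Then
\[
\E[\Delta M_n^2]\le C\|f\|_\infty^2\,n\log n,\qquad\E[\Delta|M_n|]\le C\|f\|_\infty\sqrt n\log n .
\]
\end{cor}

\begin{proof}
We have $\E w(g_i)\le1+B_0$ and $\E[1_E\,w(g_i)]\le(1+B_0)n^{-4}$, which gives the first claim. Let $\|f\|_\infty=1$. Multiply the three terms in Proposition \ref{prop:defect} by $M_n^2$, and use respectively
\[
\E M_n^4\le3n^2,\qquad\E[M_n^2\mid g_i]\le n,\qquad M_n^2\le n^2 .
\]
This bounds $\E[\Delta M_n^2]$. Finally, $\E[\Delta|M_n|]^2\le\E\Delta\cdot\E[\Delta M_n^2]$.
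\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
The first inequality is Corollary \ref{cor:defect} with $a=n$. Applying it to convolution powers of $\mu$, we obtain
\begin{equation}\label{eqn:dyadic}
0\le\frac{H_n}n-h(\mu)=\sum_{j\ge0}\frac{2H_{2^jn}-H_{2^{j+1}n}}{2^{j+1}n}\le\sum_{j\ge0}\frac{C\log(2^{j+1}n)}{2^{j+1}n}.
\end{equation}
For $n\ge2$, the last sum is at most $C(\log n)/n$.
\end{proof}

\section{Differentiability of the entropy}\label{sec:diff}

\subsection{Influence of a single step}

For $g\in\supp\mu$, define
\[
\psi_n(\mu,g):=\frac1n\sum_{i=1}^n\E[Y_n\mid g_i=g]-H_n .
\]
This will be the gradient of $H_n/n$. Up to times polynomial in $1/\mu(g)$, the error $\log n$ is comparable to $w(g)$. At later times $g$ occurs often enough to produce square root cancellation. Together these give a bound that is uniform in $n$.

\begin{lem}\label{lem:psi}
Let $\mu\in\U$ and $g\in\supp\mu$. The limit $\psi(\mu,g):=\lim_n\psi_n(\mu,g)$ exists, and for $n\ge2$,
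\begin{equation}\label{eqn:psi}
|\psi_n(\mu,g)-\psi(\mu,g)|\le\frac{C\log n}{\mu(g)\sqrt n},\qquad|\psi_n(\mu,g)|\le C\big(1-\log\mu(g)\big).
\end{equation}
If $\mu_k\in\U$ converge to $\mu$ in entropy, then $\psi(\mu_k,g)\to\psi(\mu,g)$.
\end{lem}

\begin{proof}
Write $\psi_n=\psi_n(\mu,g)$ and let $f:=1_{\{g\}}/\mu(g)-1$. Then $n\psi_n=\E[Y_nM_n]$. For $n=a+b$ and $V=g_{a+1}\cdots g_n$ we have $Y_n=Y_a-\log\mu^{*b}(V)-\Delta$. Independence and Corollary \ref{cor:defect} give
\[
|n\psi_n-a\psi_a-b\psi_b|=|\E[\Delta M_n]|\le C\mu(g)^{-1}\sqrt n\log n .
\]
By the theorem of de Bruijn and Erd\H os \cite{dBE}, if $x_{a+b}\le x_a+x_b+e_{a+b}$ with $e_n\ge0$ nondecreasing and $\sum e_n/n^2<\infty$, then $x_n/n$ converges in $[-\infty,\infty)$. So $\psi_n$ converges. The case $a=b$ bounds $|\psi_{2n}-\psi_n|$. Summing this bound over $n,2n,4n,\dots$ shows that the limit is finite and proves the first estimate in \eqref{eqn:psi}.

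Next, $\mu^{*n}(ugv)\ge\mu^{*(i-1)}(u)\mu(g)\mu^{*(n-i)}(v)$. With Corollary \ref{cor:defect}, this gives
\[
\E[Y_n\mid g_i=g]\le H_{i-1}+H_{n-i}+w(g)\le H_n+C\log n+w(g).
\]
Gibbs' inequality and Corollary \ref{cor:defect} for $\lambda=\delta_g*\mu^{*(n-i)}$ give
\[
\E[Y_n\mid g_i=g]\ge H\big(\mu^{*(i-1)}*\delta_g*\mu^{*(n-i)}\big)\ge H_{i-1}+H_{n-i}-C\log n\ge H_n-B_0-C\log n .
\]
Thus $|\psi_n|\le w(g)+C\log n$. This is at most $Cw(g)$ when $n\le n_0:=\lceil\mu(g)^{-4}\rceil+1$. When $n\ge n_0$, the first estimate in \eqref{eqn:psi} gives $|\psi_n-\psi|\le Cn^{-1/4}\log n\le C$, and hence $|\psi_n-\psi_{n_0}|\le C$. This proves the second estimate.

Finally, let $\mu_k\to\mu$ in entropy and fix $n$. On $G^n$, the function $Y_n\prod_i\mu_k(g_i)$, with $Y_n$ computed for $\mu_k$, converges pointwise. It is dominated by $-\prod_i\mu_k(g_i)\log\prod_i\mu_k(g_i)$, whose sum $nH(\mu_k)$ converges to $nH(\mu)$. Fact \ref{fact:DCT} shows that $\E Y_n$ and $\E[Y_n1_{\{g_i=g\}}]$ converge, so $\psi_n(\mu_k,g)\to\psi_n(\mu,g)$. The first estimate in \eqref{eqn:psi} is uniform for large $k$, so we may let $n\to\infty$.
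\end{proof}

\subsection{Integration along segments}

\begin{prop}\label{prop:segment}
Let $\eta=\mu_1-\mu_0$, and suppose that $\mu_t:=\mu_0+t\eta\in\U$ for all $t\in[0,1]$. Then
\[
h(\mu_1)-h(\mu_0)=\sum_{g}\eta(g)\int_0^1\psi(\mu_t,g)\,dt .
\]
Moreover, each integral has modulus at most $C\big(1-\log\max(\mu_0(g),\mu_1(g))\big)$.
\end{prop}

\begin{proof}
Fix $n$ and let $\nu:=\mu_{1/2}^{*n}$. Since $\mu_t\le2\mu_{1/2}$, the terms of the series $H(\mu_t^{*n})$ are dominated by a multiple of the summable function $\nu(1-\log\nu)$. So $H(\mu_t^{*n})$ is continuous on $[0,1]$. On a compact subinterval of $(0,1)$, the ratio $\mu_t/\mu_{1/2}$ is also bounded below, and $|\eta|\le2\mu_{1/2}$. There the same domination holds for the derivatives of each order. We may thus differentiate term by term. Using $\sum\eta(g)=0$, we get
\begin{equation}\label{eqn:grad}
\frac{d}{dt}\frac{H(\mu_t^{*n})}n=-\frac1n\sum_{i=1}^n\sum_z\big(\mu_t^{*(i-1)}*\eta*\mu_t^{*(n-i)}\big)(z)\log\mu_t^{*n}(z)=\sum_g\eta(g)\psi_n(\mu_t,g).
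\end{equation}
Since $\mu_t\ge t\mu_1$ and $\mu_t\ge(1-t)\mu_0$,
\[
\int_0^1\big(1-\log\mu_t(g)\big)\,dt\le2-\log\max(\mu_0(g),\mu_1(g)).
\]
The right side is summable against $|\eta|\le\max(\mu_0,\mu_1)$, because both entropies are finite. Integrate \eqref{eqn:grad} and let $n\to\infty$, using \eqref{eqn:psi} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lip}]
Take $B_0=B+\log2$ and $\epsilon=\epsilon_0/m$. By \eqref{eqn:nbhd}, the segment from $\mu_0$ to $\mu_1$ lies in $\U$. Now apply Proposition \ref{prop:segment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Take $B_0=H(\mu)+1$. Gibbs' inequality gives $H(\mu')\le H(\mu)+\|\mu'-\mu\|_\mu$ for every probability measure $\mu'$. Together with Fatou's lemma, this shows that convergence to $\mu$ in $\|\cdot\|_\mu$ implies convergence in entropy. In particular, for small $t$ the segment from $\mu$ to $\mu_t$ lies in $\U$.

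Let $\eta_t:=(\mu_t-\mu)/t$. Then $\|\eta_t-\eta\|_\mu\to0$, so $\eta$ has total mass zero, and $\eta_t$ is carried by $\supp\mu$ for small $t$. Proposition \ref{prop:segment} gives
\[
\frac{h(\mu_t)-h(\mu)}t=\sum_{g\in\supp\mu}\eta_t(g)\int_0^1\psi\big(\mu+s(\mu_t-\mu),g\big)\,ds .
\]
By Lemma \ref{lem:psi}, the integrand has modulus at most $C(w(g)-\log(1-s))$ and tends to $\psi(\mu,g)$ as $t\to0$. Replacing $\eta_t$ by $\eta$ therefore costs at most $C\|\eta_t-\eta\|_\mu$. By dominated convergence, the quotient tends to
\[
\sum_g\eta(g)\psi(\mu,g)=\lim_{n\to\infty}\sum_g\eta(g)\psi_n(\mu,g)=\sigma(\mu,\eta).
\]

For continuity, let $\Phi_k:=|\eta_k|(1-\log\mu_k)$. By Fatou's lemma, the sum of $\Phi_k$ over $\supp\mu$ has lower limit at least $\|\eta\|_\mu$. Since the total sum tends to $\|\eta\|_\mu$, so does the sum over $\supp\mu$, and the sum over the complement tends to $0$. We have $|\eta_k\psi(\mu_k,\cdot)|\le C\Phi_k$. Lemma \ref{lem:psi} and Fact \ref{fact:DCT}, applied on $\supp\mu$, now give $\sigma(\mu_k,\eta_k)\to\sigma(\mu,\eta)$.
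\end{proof}

\section{Second order behaviour}\label{sec:second}

\subsection{Modulus of continuity of the derivative}

\begin{proof}[Proof of Theorem \ref{thm:second}(1)]
For $|t|\le\frac12$ the measures $\mu_t:=\mu+t\eta$ lie between $\mu/2$ and $3\mu/2$, so they belong to a single class $\U$. The function $f_t:=\eta/\mu_t$ has $\mu_t$-mean zero, and $|f_t|\le2$. Let
\[
M:=\sum_{i\le2n}f_t(g_i),\qquad M':=M^2-\sum_{i\le2n}f_t(g_i)^2 .
\]
The first two derivatives of $\prod_{i\le2n}\mu_t(g_i)$ are obtained by multiplying it by $M$ and by $M'$. Let $X$ be a function of $g_1,\dots,g_{2n}$, with law $p_t$. Differentiating term by term as in Proposition \ref{prop:segment}, we find
\[
\frac d{dt}H(p_t)=-\E_t[M\log p_t(X)],\qquad\frac{d^2}{dt^2}H(p_t)=-\E_t[M'\log p_t(X)]-\E_t\big[\E_t[M\mid X]^2\big].
\]
The last expectation lies between $0$ and $\E_tM^2\le8n$.

Apply this to $X=(Z_n,Z_n^{-1}Z_{2n})$ and to $X=Z_{2n}$. The two values of $-\log p_t(X)$ differ by the defect $\Delta$. By Corollary \ref{cor:defect}, the function $F_n(t):=\big(2H(\mu_t^{*n})-H(\mu_t^{*2n})\big)/2n$ satisfies
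\[
|F_n'|\le Cn^{-1/2}\log(2n),\qquad|F_n''|\le C\log(2n).
\]
As in \eqref{eqn:dyadic}, $F(t)=H(\mu_t)-\sum_{j\ge0}F_{2^j}(t)$, and $H(\mu_t)$ has bounded second derivative. Hence
\[
|F'(t)-F'(s)|\le C\sum_{j\ge0}(j+1)\min\{|t-s|,2^{-j/2}\}\le C|t-s|\log^2\frac2{|t-s|}.\qedhere
\]
\end{proof}

\subsection{An exactly solvable model}

Our example uses long words that can be produced either by one step or by many small steps. We arrange for these ambiguities to be nested, so that the entropy can be computed exactly.

Fix a large integer $j_0$. List the letters $a,b$, followed by $c_j,d_j,e_j$ for $j=j_0,j_0+1,\dots$. Identify the $i$-th letter with $\mathsf x^i\mathsf y$ in the free group $\langle\mathsf x,\mathsf y\rangle$. The letters freely generate a free semigroup. The word length $|\cdot|$ of the group is additive on it, and $|c_j|,|d_j|,|e_j|\le3j$.

A \emph{bracket of level $j$} is a word
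\begin{equation}\label{eqn:bracket}
x=c_j\,y_1\,e_j\,y_2\,e_j\cdots e_j\,y_N\,d_j,
\end{equation}
where the $y_i$ are possibly empty words in $a$, $b$ and the letters of index less than $j$. Two occurrences of brackets in a word are nested or disjoint. Otherwise each would contain an end of the other in its interior, and each would have smaller level than the other.

Let $\lambda$ be a measure of mass at most $1$ whose support consists of some letters and a set $\B$ of brackets written in those letters. Put
\[
Q(z):=\sum_{n\ge0}\lambda^{*n}(z),\qquad W(x):=Q(x)-\lambda(x)\quad(x\text{ a bracket}).
\]
So $W(x)$ is the total weight of the factorizations of $x$ into at least two steps. For $g_1,\dots,g_n\in\supp\lambda$, we claim that
\begin{equation}\label{eqn:exact}
\log Q(g_1\cdots g_n)=\sum_i\log\lambda(g_i)+\sum_{i:\,g_i\in\B}\log\frac Q\lambda(g_i)+\sum_{i<l:\ g_i\cdots g_l\in\B}\log\frac QW(g_i\cdots g_l).
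\end{equation}
Indeed, every factorization of a word $z$ cuts it at both ends of each maximal occurrence of an element of $\B$. Hence $Q(z)$ is the product of $Q(x)$ over these occurrences and of $\lambda$ over the remaining letters. Likewise, $W(x)$ is the corresponding product for the maximal proper occurrences in $x$. In the given factorization, a maximal occurrence $x$ is either one step or a run of several steps. In the first case write $Q(x)=\frac Q\lambda(x)\lambda(x)$. In the second write $Q(x)=\frac QW(x)W(x)$ and expand $W(x)$ recursively. This gives \eqref{eqn:exact}.

\begin{lem}\label{lem:exact}
If $\lambda$ is a probability measure with finite first moment, then
\[
h(\lambda)=H(\lambda)-\sum_{x\in\B}\lambda(x)\,\varphi\Big(\log\frac{W(x)}{\lambda(x)}\Big),\qquad\varphi(s):=(1+e^s)\log(1+e^s)-se^s .
\]
\end{lem}

\begin{proof}
A finite first moment implies $H(\lambda)<\infty$. Since $|Z_k|\ge k$, we have $\sum_zQ(z)(1+|z|)^{-2}\le2$. By Jensen's inequality,
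\[
0\le\E\log\frac{Q(Z_n)}{\lambda^{*n}(Z_n)}\le\log2+2\,\E\log(1+|Z_n|)=O(\log n).
\]
Thus $h(\lambda)=-\lim\frac1n\E\log Q(Z_n)$. Now take expectations in \eqref{eqn:exact}. The expected number of runs of at least two steps spelling $x$ lies between $(n-|x|)^+W(x)$ and $nW(x)$, and the last two sums have nonnegative terms. We obtain $H(\lambda)-h(\lambda)=\sum_{\B}\big(\lambda\log\frac Q\lambda+W\log\frac QW\big)$, which is the claimed formula.
\end{proof}

From now on $\lambda(a)=\lambda(b)=\frac14$. We put $\eta:=\frac14(\delta_a-\delta_b)$ and $\lambda_t:=\lambda+t\eta$, and define $Q_t$ and $W_t$ using $\lambda_t$. Let
\[
\kappa(y):=\frac d{dt}\Big|_{t=0}\log Q_t(y),\qquad\theta(x):=\frac d{dt}\Big|_{t=0}\log W_t(x).
\]

\begin{lem}\label{lem:fisher}
Suppose that $\lambda$ has finite support and mass $1-\rho<1$. Then $\pi:=\rho Q$ is a probability measure, and
\[
\rho\,\E_\pi|y|=\sum_g\lambda(g)|g|,\qquad\E_\pi\kappa=0,\qquad\rho\,\E_\pi\kappa^2=\frac12-\sum_{x\in\B}\frac{\lambda(x)W(x)}{Q(x)}\theta(x)^2 .
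\]
\end{lem}

\begin{proof}
The measure $\pi$ is the law of the final position of the $\lambda$-walk, killed with probability $\rho$ before each step. On average this walk has $\lambda(g)/\rho$ steps equal to $g$, and $W(x)/\rho$ runs of at least two steps spelling $x$. The first identity follows.

The lifetime has an exponential tail, so we may differentiate $\sum_yQ_t(y)=1/\rho$ twice. This gives $\E_\pi\kappa=0$ and $\E_\pi\kappa^2=-\frac{d^2}{dt^2}\big|_{t=0}\E_\pi\log Q_t$. Averaging \eqref{eqn:exact} for $\lambda_t$ over the killed $\lambda$-walk, we get
\[
\rho\,\E_\pi\log Q_t=\tfrac14\log(1-t^2)+\sum_{x\in\B}\big(Q(x)\log Q_t(x)-W(x)\log W_t(x)\big)+\text{const}.
\]
Since $Q_t(x)-W_t(x)$ is constant, the term indexed by $x$ has second derivative $W^2\theta^2(\frac1W-\frac1Q)=\lambda W\theta^2/Q$ at $t=0$.
\end{proof}

\subsection{Failure of the second derivative}

\begin{proof}[Proof of Theorem \ref{thm:second}(2)]
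Let $\omega_j:=1/\big(j(\log j)^2(\log\log j)^2\big)$. For $j_0$ large,
\begin{equation}\label{eqn:omega}
\sum_{j\ge j_0}\omega_j\log j\le\frac18,\qquad\sum_{j\ge j_0}\omega_j\log j\,\log\log j=\infty .
\end{equation}

\emph{Step 1: construction of $\mu$.} We start with $\mu(a)=\mu(b)=\frac14$ and define $\mu$ level by level. Let $\lambda_j$ be the finitely supported part defined before level $j$. Let $1-\rho_j$ be its mass and $\Lambda_j$ its first moment. For an integer $K\ge2$ to be chosen, put $T_j:=K/\rho_j$ and
\[
\mu(e_j):=\rho_j(1-1/K),\qquad\mu(c_j)=\mu(d_j):=1/(4T_j).
\]
These weights and $\lambda_j$ determine $W_t(x)$ for every bracket $x$ of level $j$, and later choices do not affect it. We will find a finite set $\B_j$ of brackets of level $j$ such that
\begin{gather}
\omega_j\le T_j\sum_{x\in\B_j}W(x)\le2\omega_j,\label{eqn:mass}\\
\tfrac1{16}T_j\log j\le\theta(x)^2\le\tfrac14T_j\log j,\qquad|x|\le(3\Lambda_j+9j_0)T_j\qquad(x\in\B_j).\label{eqn:score}
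\end{gather}
We then set $\mu(x):=\sqrt{\log j}\;W(x)$ for $x\in\B_j$. By \eqref{eqn:omega} and \eqref{eqn:mass}, $\mu(\B_j)\le1/(4T_j)$. Thus $0<\rho_{j+1}\le\rho_j/2$, and in particular $j\rho_j\le j_0$ at every level.

To find $\B_j$, apply Lemma \ref{lem:fisher} to $\lambda_j$. By \eqref{eqn:omega} and the conditions at earlier levels, $\frac14\le\rho_j\E_\pi\kappa^2\le\frac12$. For $x$ as in \eqref{eqn:bracket} with $K<N\le2K$, we have
\[
T_jW(x)=\frac{(1-1/K)^{N-1}}{16K}\prod_{i=1}^N\pi(y_i),\qquad\theta(x)=\sum_{i=1}^N\kappa(y_i),\qquad|x|\le\sum_{i=1}^N|y_i|+9j_0T_j .
\]
The measure $\pi$ does not depend on $K$. Let the $y_i$ be independent with law $\pi$, and let $K\to\infty$. Uniformly in $N\in(K,2K]$, the law of large numbers gives the length bound in \eqref{eqn:score} with probability tending to $1$. By the central limit theorem, $\theta(x)/\sqrt{T_j}$ is asymptotically a centred Gaussian with variance in $[\frac14,1]$. Such a Gaussian lies in $[\frac14\sqrt{\log j},\frac12\sqrt{\log j}]$ with probability at least $\frac14\sqrt{\log j}\,(2\pi j)^{-1/2}\ge2j^{-2/3}$, provided that $j_0$ is large.

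So for large $K$, condition \eqref{eqn:score} has probability at least $j^{-2/3}$ for each such $N$. Since $(1-1/K)^{2K}\ge\frac1{16}$, the sum of $T_jW(x)$ over these brackets is at least $j^{-2/3}/256$, which exceeds $\omega_j$ for $j_0$ large. Each single term is at most $1/(16K)$, which is at most $\omega_j$ for large $K$. Hence a finite subfamily satisfies \eqref{eqn:mass}. This completes level $j$.

Since $\rho_j\to0$, the resulting $\mu$ is a probability measure. It is non-elementary, because $a$ and $b$ do not commute, and $|\eta|\le\mu$. Moreover,
\[
\Lambda_{j+1}\le\Lambda_j+3j\rho_j+2\omega_j\sqrt{\log j}\,(3\Lambda_j+9j_0).
\]
Both $\sum j\rho_j$ and $\sum\omega_j\sqrt{\log j}$ converge, so $\Lambda_j$ is bounded. Thus $\mu$ has finite first moment.

\emph{Step 2: the second difference.} For $x\in\B:=\bigcup_j\B_j$, let $s_x(t):=\log(W_t(x)/\mu(x))$ and $u_x:=\varphi\circ s_x$. By Lemma \ref{lem:exact},
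\[
F(t)=H(\mu+t\eta)-\sum_{x\in\B}\mu(x)u_x(t),
\]
and the first term is smooth near $0$.

The function $W_t(x)$ is a positive combination of terms $(1+t)^k(1-t)^l$ with $k+l\le|x|$. On $[-\frac12,\frac12]$ each term becomes log-convex after multiplication by $e^{2|x|t^2}$, and sums of log-convex functions are log-convex. Hence $s_x''\ge-4|x|$. Also,
\[
\varphi'(s)=e^s\log(1+e^{-s})\in(0,1),\qquad\varphi''(s)=e^s\Big(\log(1+e^{-s})-\frac1{1+e^s}\Big)>0 .
\]
It follows that $u_x''+4|x|\ge\varphi''(s_x)(s_x')^2\ge0$ on $[-\frac12,\frac12]$. For $x\in\B_j$ we have $e^{-s_x(0)}=\sqrt{\log j}$, so
\[
\mu(x)\big(u_x''(0)+4|x|\big)\ge W(x)\,\theta(x)^2\big(\tfrac12\log\log j-1\big).
\]
Fatou's lemma and \eqref{eqn:omega}--\eqref{eqn:score} now give
\[
\liminf_{t\to0}\sum_{x\in\B}\mu(x)\left(\frac{u_x(t)+u_x(-t)-2u_x(0)}{t^2}+4|x|\right)\ge\sum_{j\ge j_0}\frac{\omega_j\log j}{16}\big(\tfrac12\log\log j-1\big)=\infty .
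\]
Since $\sum_x\mu(x)|x|$ is finite, $\big(F(t)+F(-t)-2F(0)\big)/t^2$ tends to $-\infty$.
\end{proof}

\end{document}
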